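\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cl}{cl}
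\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be a projective hyperk\"ahler variety. Its N\'eron--Severi Lie
algebra acts on $H^\bullet(X,\Q)$, and Oberdieck predicted that this action
lifts to correspondences modulo rational equivalence. We prove this for $X$
of $K3^{[n]}$, generalized Kummer or OG10 type, provided that the Picard rank
is at least three, or equals two and no nonzero divisor class is isotropic.
These varieties therefore have a Chow--K\"unneth decomposition which satisfies
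the hard Lefschetz theorem.

We also show, for every projective hyperk\"ahler variety, that a derived
autoequivalence which is trivial on cohomology acts on the Chow motive through
a cohomologically trivial automorphism of the variety.
\end{abstract}

\title[Chow motives and the N\'eron--Severi Lie algebra]{Chow motives of
hyperk\"ahler varieties and the N\'eron--Severi Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\subsection{The Lie algebra $\g_{NS}(X)$ and the ring of correspondences}
Let $X$ be a complex projective hyperk\"ahler variety of dimension $2n$ with
Beauville--Bogomolov form $(-,-)$. Chow groups are taken with rational
coefficients. Composition of correspondences makes
$$\cA=\CH^\bullet(X\times X),\qquad \cA_k=\CH^{2n+k}(X\times X)$$
a graded ring, and the cycle class is a homomorphism
$\cl:\cA\to\End H^\bullet(X,\Q)$. A class $a\in\NS(X)_\Q=\CH^1(X)$ gives the
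correspondence $e_a=\Delta_*a\in\cA_1$. Its class $\sE_a=\cl(e_a)$ is cup
product with $a$.

Let $\sH$ act on $H^i(X,\Q)$ by $i-2n$. When $(a,a)\neq0$, the operators
$\sE_a$ and $\sH$ belong to a unique $\mathfrak{sl}_2$-triple
$(\sE_a,\sH,\Lambda_a)$. These triples generate the N\'eron--Severi Lie
algebra $\g_{NS}(X)=\g_{-2}\oplus\g_0\oplus\g_2$ of Looijenga and Lunts
\cite{LL}.

\begin{conj}\label{conj}
There is a homomorphism of Lie algebras $\rho:\g_{NS}(X)\to\cA$ such that
$\cl\circ\rho$ is the natural inclusion, $\rho(\sE_a)=e_a$ for all $a$, and
$\rho(\g_{2k})\subset\cA_k$ for all $k$.
\end{conj}

Oberdieck \cite{Ob1} constructed such a lift for Hilbert schemes of points on
K3 surfaces, using Nakajima operators, and stated the expectation that one
exists for every $X$; see also \cite{NOY} and \cite[Question 4.2]{Ob2}. The
analogue for abelian varieties is due to K\"unnemann \cite{Ku} and Moonen
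\cite{Mo}. Kretschmer \cite{Kr} gave partial evidence for Fano varieties of
lines on cubic fourfolds.

For more general $X$ the results known to us are modulo homological
equivalence. The operators $\Lambda_a$ are algebraic for $K3^{[n]}$ type by
Charles and Markman \cite{CM}, and for OG10 type by Hartlieb and Shah
\cite{HS}. Maulik, Shen and Yin \cite{MSY} study Fourier--Mukai transforms on
homological motives of $K3^{[n]}$ type, and pass to Chow motives under a
Franchetta hypothesis. The difficulty in Conjecture \ref{conj} is to prove the
commutation relations modulo rational equivalence.

We impose the following condition on $X$.

\medskip
$(*)$ Either $\rk\NS(X)\geq3$, or $\rk\NS(X)=2$ and $(a,a)\neq0$ for every
nonzero $a\in\NS(X)$.
\medskip

\begin{thm}\label{main}
Let $X$ be of $K3^{[n]}$, generalized Kummer or OG10 type, and assume $(*)$.
Then Conjecture \ref{conj} holds for $X$. The lift can be chosen so that the
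transpose of $\rho(\sH)$ is $-\rho(\sH)$.
\end{thm}

This gives Murre's conjecture on Chow--K\"unneth decompositions \cite{Mu} and
the hard Lefschetz theorem for Chow motives.

\begin{cor}\label{ck}
Let $X$ be as in Theorem \ref{main}.

(1) There are orthogonal idempotents $\pi_0,\dots,\pi_{4n}\in\cA_0$ with sum
$\Delta$, such that $\cl(\pi_i)$ is the projector onto $H^i(X,\Q)$ and
$\pi_i^t=\pi_{4n-i}$.

(2) Put $\mathfrak h^i(X)=(X,\pi_i)$. If $(a,a)\neq0$ and $0\leq k\leq2n$,
then
$$e_a^k:\mathfrak h^{2n-k}(X)\longrightarrow\mathfrak h^{2n+k}(X)(k)$$
is an isomorphism of Chow motives.
\end{cor}

Earlier Chow--K\"unneth decompositions for hyperk\"ahler varieties come from
finite-dimensionality of the motive or from an explicit model, such as a
Hilbert scheme or a variety of lines \cite{SV}. We use neither. Condition
$(*)$ holds, for instance, for all smooth projective moduli spaces of stable
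sheaves of dimension at least $4$ on a K3 surface of Picard rank at least $2$.
It also holds whenever $X$ has infinitely many birational automorphisms.

\begin{remark}
We do not prove Conjecture \ref{conj} in Picard rank one, nor in Picard rank
two when there is an isotropic class. The deformation type enters only through
Theorem \ref{partners}, which we quote. For generalized Kummer and OG10 type
that theorem comes from the recent preprints \cite{DWZ} and \cite{HS}.
\end{remark}

\subsection{Autoequivalences which are trivial on cohomology}
Let $\alpha\in\Br(X)$. The kernel $K$ of a Fourier--Mukai autoequivalence of
$D^b(X,\alpha)$ has a Mukai vector $v(K)\in\cA^\times$. The Bloch--Beilinson
conjectures suggest that $v(K)$ is controlled by its cohomology class. Our
second result needs no assumption on the deformation type or the Picard rank.

\begin{thm}\label{torelli}
Let $X$ be a projective hyperk\"ahler variety and $K$ the kernel of a
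Fourier--Mukai autoequivalence of $D^b(X,\alpha)$. If $\cl(v(K))=\id$, then
$v(K)\in\CH^\bullet(X\times X)$ is the class of the graph of an automorphism
of $X$ which acts trivially on $H^\bullet(X,\Q)$.
\end{thm}

For K3 surfaces, the triviality of the action on Chow groups was proved by
Huybrechts \cite{Hu2}, and in the twisted case by Li, Yu and Zhang
\cite[Thm.~3.6]{LYZ}. As in \cite{Hu2} and \cite{HMS}, we deform the kernel
until it becomes simple. In higher dimension a generic deformation of $X$
still carries many vector bundles. We remove them by deforming $X$ together
with a gerbe of infinite order, after which only sheaves with finite support
survive.

\subsection{From autoequivalences to the Lie algebra}
Tensor products with line bundles, on $X$ and on a Fourier--Mukai partner of
$X$, generate a subgroup of $\cA^\times$. By Theorem \ref{torelli}, the
relations which this group satisfies in cohomology hold in $\cA$ up to a
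finite group. Under $(*)$ the units of a real quadratic field supply a Zariski
dense set of relations. We pass to its closure and differentiate.

In cohomology, $\g_{NS}(X)$ is compared with the Zariski closure of the group
of autoequivalences in \cite{GLO} and \cite{Lu}. For abelian varieties the
passage from a discrete group to an algebraic group acting on the Chow ring is
in \cite{Be}. The use of units is familiar from the rigidity of $SL_2$ over
rings of integers \cite{Se}.

\subsection{Organization of the paper}
Section 2 fixes notation and states the results on derived equivalences that
we quote. Theorem \ref{torelli} is proved in Section 3. In Section 4 we lift
$\g_{NS}(X)$ to $\cA$ without regard to the grading. In Section 5 we make the
lift homogeneous and deduce Theorem \ref{main} and Corollary \ref{ck}.

\section{Generalities and Fourier partners}

\subsection{The Lie algebras $\g_{tot}$ and $\g_{NS}$}
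We put $N=\NS(X)_\Q$ and write $U$ for the rational hyperbolic plane. The Lie
algebra $\g_{tot}(X)$ is generated by the Lefschetz triples of all
nonisotropic classes in $H^2(X,\Q)$. We need the following description
\cite{LL}, \cite{Ve}, in the normalization of \cite{Ob1}.

One has $\g_{tot}(X)\simeq\mathfrak{so}(H^2(X,\Q)\oplus U)$. The operator
$\sF_b=(b,b)\Lambda_b$ extends to a linear function of $b\in H^2(X,\Q)$. The
maps $a\mapsto\sE_a$ and $b\mapsto\sF_b$ identify $H^2(X,\Q)$ with the parts
of $\g_{tot}(X)$ of degrees $2$ and $-2$, compatibly with Hodge structures.
With the notation
$$\{a,b,c\}=2(a,b)c+2(b,c)a-2(a,c)b$$
we have
\begin{equation}\label{jordan}
[[\sE_a,\sF_b],\sE_c]=\sE_{\{a,b,c\}},\qquad
[[\sE_b,\sF_a],\sF_c]=-\sF_{\{a,b,c\}}.
\end{equation}
For a nonzero nondegenerate subspace $V\subset H^2(X,\Q)$, the operators
$\sE_a,\sF_a$ with $a\in V$ generate $\mathfrak{so}(V\oplus U)$. Its part of
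degree zero is $\mathfrak{so}(V)\oplus\Q\sH$. For $V=N$ we obtain
$\g_{NS}(X)$.

\subsection{Twisted kernels}
We represent a Brauer class $\alpha$ by a $\mu_s$-gerbe, and $\alpha$-twisted
sheaves by sheaves of weight one on it. The gerbe has the same rational Chow
ring and cohomology as its base. So a twisted complex has a Chern character in
$\CH^\bullet(X)$. For a twisted sheaf its leading term is the effective cycle
of the support.

For a twisted kernel $K$ on $X\times Y$ put
$v(K)=\ch(K)\sqrt{\td_{X\times Y}}$. By Riemann--Roch, $v$ takes composition
of kernels to composition of correspondences. Tensor product with a line
bundle of class $a$ has Mukai vector $\exp(e_a)$. If $K$ has nonzero rank, put
$\kappa(K)=\ch(K)\exp(-c_1(K)/\rk K)$.

\subsection{Fourier partners}

\begin{defn}\label{partner}
A {\bfseries Fourier partner} of $X$ consists of a projective hyperk\"ahler
variety $Y$ and a Fourier--Mukai equivalence $D^b(X,\alpha)\to D^b(Y,\alpha')$
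whose kernel $\cE$ has nonzero rank and the following property. The
correspondence $\kappa(\cE)\sqrt{\td_{X\times Y}}$ maps $H^i(X,\Q)$ onto
$H^{4n-i}(Y,\Q)$ for all $i$, and conjugates $\g_{tot}(X)$ to $\g_{tot}(Y)$.
\end{defn}

If $\alpha$ and $\alpha'$ are trivial, the last property is automatic by
\cite[Thm.~A]{Ta} and \cite[Lemma 4.1]{Ma}.

\begin{thm}\label{partners}
Every projective hyperk\"ahler variety of $K3^{[n]}$, generalized Kummer or
OG10 type has a Fourier partner.
\end{thm}

For $K3^{[n]}$ type this is due to Markman \cite[Thm.~8.4]{Ma} and
Kapustka--Kapustka \cite[Thm.~2.3]{KK}; see the account in \cite{MSYZ}. For
OG10 type it is due to Hartlieb and Shah \cite{HS}, and for generalized Kummer
type to Donovan, Wang and Zhang \cite{DWZ}. In each case a locally free kernel
with the required properties is constructed for one pair of varieties and is
deformed along twistor paths. It remains the kernel of an equivalence, the
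conditions on $\kappa(\cE)$ are preserved by parallel transport, and every $X$
of the given type is reached by \cite[Lemma 5.7]{Ma}.

Theorem \ref{main} is thus a special case of the next statement.

\begin{thm}\label{general}
Let $X$ be a projective hyperk\"ahler variety which satisfies $(*)$ and has a
Fourier partner. Then Conjecture \ref{conj} holds for $X$, with
$\rho(\sH)^t=-\rho(\sH)$.
\end{thm}

\section{Cohomologically trivial autoequivalences}

In this section $X$, $\alpha$ and $K$ are as in Theorem \ref{torelli}. Atiyah
classes are normalized so that $\ch=\tr\exp(\at)$.

\subsection{A formal deformation with a gerbe}\label{setup}
Let $\sigma$ be the symplectic form. Fix an ample line bundle $L$ and put
$\omega=c_1(L)$. Let $\xi\in H^1(X,T_X)$ be the class with
$\xi\ctr\sigma=\omega$. Contraction with $\xi$ is a derivation $\partial$ of
the ring $H^\bullet(X,\C)=\bigoplus H^q(X,\Omega^p_X)$, and
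$\partial\sigma=\omega$. Applying $\partial$ to $\omega\sigma^n=0$ gives
$(\partial\omega)\sigma^n=-n\omega^2\sigma^{n-1}$. The right side is nonzero
by the Fujiki relation. Hence $\partial\omega$ is a nonzero multiple of
$\bar\sigma$.

Put $R=\C[[t]]$ and $R_m=R/t^{m+1}$. Deformations of $X$ are unobstructed, so
there is a smooth formal scheme $\cX$ over $R$ with closed fibre $X$ and
Kodaira--Spencer class $\xi$. Put $\cW=\cX\times_R\cX$, and let $X_m,W_m$ be
the reductions over $R_m$. The gerbe of $\alpha$ extends uniquely to $\cX$.

Choose transition functions of $L$ on an affine cover, and lift them to units
$g_{ij}$ on $\cX$. Then
$$a_{ijk}=(g_{ij}g_{jk}g_{ki})^{-1}$$
is a cocycle with values in $1+t\cO_\cX$. So $a^c=\exp(c\log a)$ is defined
for every $c\in\C$. We call a sheaf or a complex on $\cX$ {\it $c$-twisted} if
it is twisted by $\alpha a^c$. On $\cW$ we use this term for the twist
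$p_1^*(\alpha a^c)^{-1}\cdot p_2^*(\alpha a^c)$. On the closed fibre the
notion does not depend on $c$. We need two observations.

\medskip
(A) One may take $c$ to be an indeterminate and work over $R_m[c]$. Suppose
that a twisted perfect complex $E$ on the closed fibre has been lifted to a
$c$-twisted complex over $R_{m-1}[c]$. The obstruction to lifting it over
$R_m[c]$ is a polynomial
$$o(c)\in\Ext^2(E,E)\otimes\C[c].$$
Its value at a complex number is the obstruction for the corresponding
specialization. This is the obstruction theory of \cite[Thm.~3.1.1]{Li}, or of
\cite[IV.3.1]{Il} for sheaves, applied on the $\mathbb G_m$-gerbe of the
twist.

\medskip
(B) Let $c=1/r$ with $r$ a positive integer. \'Etale local $r$-th roots of the
transition functions of $L$ lift uniquely to $r$-th roots of the $g_{ij}$.
These define a line bundle twisted by the product of $a^{-1/r}$ and a cocycle
with values in $\mu_r$. Tensoring with it identifies $1/r$-twisted complexes
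on $X_m$ with complexes of weight one on a gerbe with {\it finite} band over
$X_m$. This gerbe is a smooth proper Deligne--Mumford stack over $R_m$, with
the same Hodge and de Rham cohomology as $X_m$. On the closed fibre the
identification is $E\mapsto E\otimes L^{1/r}$, where $L^{1/r}$ is the
tautological root of $L$. The same holds on $W_m$, with
$L^{-1/r}\boxtimes L^{1/r}$ in place of $L^{1/r}$.

\begin{lemma}\label{finite}
There is $c\in\C$ with the following property. If $\cF$ is a coherent
$c$-twisted sheaf on $\cX$ without $t$-torsion, then $F=\cF/t\cF$ has finite
support.
\end{lemma}

\begin{proof}
Let $F$ be any coherent $\alpha$-twisted sheaf on $X$, and let $o(c)$ be the
obstruction to deforming it to a flat $c$-twisted sheaf on $X_1$. For $c=1/r$
it is, by (B) and \cite[IV.3.1]{Il}, the product of the Atiyah class of
$F\otimes L^{1/r}$ and the Kodaira--Spencer class. So up to a universal sign
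$$o(c)=\xi\ctr\at(F)+c\,(\partial\omega)\cdot\id_F .$$
By (A) this formula holds for all $c$. Multiply it by $\exp(\at(F))$ and take
the trace, as in \cite[\S4]{BF}. We find that if $F$ deforms, then $y=\ch(F)$
satisfies
\begin{equation}\label{firstorder}
\partial y+c\,(\partial\omega)\,y=0 .
\end{equation}

There are countably many $y\in H^\bullet(X,\Q)$. For each $y$ with
$\bar\sigma y\neq0$, equation \eqref{firstorder} has at most one solution $c$.
Choose $c$ different from all these solutions. Then \eqref{firstorder} implies
$\bar\sigma y=0$ and $\partial y=0$.

Now let $F=\cF/t\cF\neq0$ be as in the statement, and let $z$ be the leading
term of $\ch(F)$. We have $\bar\sigma z=0$ and $\partial z=0$. Since $z$ is
real, $\sigma z=0$. Therefore $\omega z=\partial(\sigma z)=0$. But $z$ is the
class of a nonzero effective cycle and $\omega$ is ample. So this cycle has
dimension zero.
\end{proof}

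\subsection{Deformation of the kernel}
For a twisted perfect complex $E$ on a smooth projective variety $W$, the
semiregularity map of Buchweitz and Flenner \cite{BF} has the components
$$\tau_q:\Ext^2(E,E)\to H^{q+2}(W,\Omega^q_W),\qquad
\tau_q(\phi)=\tr(\phi\circ\at(E)^q)/q! .$$
The complex $E$ is {\it semiregular} if $\bigoplus_q\tau_q$ is injective.
Tensoring $E$ with a twisted line bundle $M$ multiplies this map by
$\exp(c_1(M))$, so it preserves semiregularity.

The next lemma is known for untwisted kernels \cite[Cor.~8.5]{Ri}. We include
a proof which allows a twist.

\begin{lemma}\label{semireg}
The kernel $K$ is semiregular.
\end{lemma}

\begin{proof}
For a twisted complex $E$ on $X\times X$ consider the map
\begin{equation}\label{ev}
\bigoplus_{p,q}H^p(X,\wedge^qT_X)\to\Ext^\bullet(E,E),\qquad
\zeta\mapsto p_1^*\zeta\ctr\at(E)^q/q! .
\end{equation}
It involves only the component of $\at(E)$ along the first factor.

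Let $I$ be the kernel of the identity functor. The map \eqref{ev} for $E=I$
comes from a morphism
$\bigoplus\wedge^qT_X[-q]\to Rp_{1*}R\mathcal Hom(I,I)$. This morphism is a
quasi-isomorphism: the question is \'etale local, and locally it is the usual
identification $\wedge^qT_X=\mathcal Ext^q(\cO_\Delta,\cO_\Delta)$. So
\eqref{ev} is bijective for $E=I$. The functor $E\mapsto K\circ E$ is an
equivalence which takes $I$ to $K$. It acts on the second factor only, so it
commutes with the Atiyah class along the first factor. Hence \eqref{ev} is
bijective for $E=K$.

Let $\phi\in\Ext^2(K,K)$ be killed by all $\tau_q$. For every $\zeta$ we have
$$\tr\big(\phi\circ(p_1^*\zeta\ctr\at(K)^q/q!)\big)
=\pm\,p_1^*\zeta\ctr\tau_q(\phi)=0 .$$
Thus $\phi$ is orthogonal to $\Ext^{4n-2}(K,K)$. The canonical bundle of
$X\times X$ is trivial, so $\phi=0$ by Serre duality.
\end{proof}

We use the following theorem of Pridham.

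\begin{thm}[{\cite[Introduction]{Pr}}]\label{pridham}
Let $A$ be a local Artinian $\C$-algebra, $J\subset A$ an ideal of square
zero, and $T$ a smooth Artin stack over $A$. Let $E$ be a perfect complex on
$T\otimes_AA/J$, and let $o$ be the obstruction to lifting it to $T$. The
horizontal lift of $\ch_p(E)$ to $H^{2p}(T,\Omega^\bullet_{T/A})$ lies in
$F^p$ if and only if the class $\tau_{p-1}(o)\in H^{p+1}(T,J\Omega^{p-1}_{T/A})$
maps to zero in $H^{2p}(T,\Omega^{<p}_{T/A})$.
\end{thm}

\begin{prop}\label{deforms}
For every $c\in\C$ there is a $c$-twisted perfect complex $\cK$ on $\cW$
whose derived restriction to $X\times X$ is $K$.
\end{prop}

\begin{proof}
We first lift $K$ over $R_m[c]$, with $c$ an indeterminate, by induction on
$m$. Let $o(c)$ be the obstruction at the $m$-th step. Put $c=1/r$, and apply
Theorem \ref{pridham} to the stack over $W_m$ given by (B), with $J=(t^m)$.
On the closed fibre our complex is $K\otimes(L^{-1/r}\boxtimes L^{1/r})$. By
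assumption $K$ and $\cO_\Delta$ have the same Chern character in cohomology.
Hence the Chern character of our complex is
$$\ch(\cO_\Delta)\exp\big((p_2^*\omega-p_1^*\omega)/r\big)=\ch(\cO_\Delta).$$
Its horizontal lift is the Chern character of the structure sheaf of the
diagonal of $W_m$. So its component in degree $2p$ lies in $F^p$.

The Hodge cohomology groups of $W_m$ are free over $R_m$, and the Hodge to de
Rham spectral sequence degenerates \cite[Thm.~5.5]{De}. So the last map in
Theorem \ref{pridham} is injective, and the semiregularity map kills the
obstruction. By Lemma \ref{semireg} the obstruction vanishes. Thus $o(1/r)=0$
for all $r$, and the polynomial $o(c)$ is zero. This completes the induction.

Specializing $c$ gives a compatible system of perfect complexes $K_m$ on
$W_m$. We take $\cK=R\varprojlim K_m$. It is perfect and restricts to $K$:
this can be checked on affine charts, where it is the standard fact about
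compatible systems of perfect complexes over a $t$-adically complete ring.
\end{proof}

\subsection{Proof of Theorem \ref{torelli}}
Fix $c$ as in Lemma \ref{finite} and $\cK$ as in Proposition \ref{deforms}.
Let $\cF^i$ be the quotient of the cohomology sheaf $\mathcal H^i(\cK)$ by its
$t$-torsion.

If a coherent sheaf $\mathcal Q$ on $\cW$ is killed by a power of $t$, its
derived restriction to $X\times X$ has class zero in the Grothendieck group.
Indeed, a filtration reduces us to the case $t\mathcal Q=0$, and then the
restriction has the cohomology sheaf $\mathcal Q$ in degrees $0$ and $-1$.
Consequently
\begin{equation}\label{class}
[K]=\sum_i(-1)^i[\cF^i/t\cF^i].
\end{equation}

We use the subscript $\eta$ for the rigid analytic generic fibre over
$\C((t))$; see \cite{Bo}. A coherent sheaf has zero generic fibre exactly when
it is killed by a power of $t$. Cohomology on the generic fibre is obtained by
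inverting $t$. The twists are trivial on \'etale charts of $\cX$ and $\cW$, so
they play no role in local arguments.

\medskip
\noindent{\it Step 1. The fibres of $\cK_\eta$ are shifted points.}
Let $x$ be a point of $\cX_\eta$, and $R'$ the ring of integers of its residue
field $k(x)$. Then $x$ comes from a morphism $\Spf R'\to\cX$, which sends the
closed point to some $x_0\in X$. The twist is trivial on $\Spf R'$. Pulling
back $\cK$ along the first factor gives a $c$-twisted perfect complex $P$ on
$\cX\otimes_RR'$. Its restriction to the closed fibre is the image of
$\cO_{x_0}$ under our autoequivalence.

The complex $\RHom(P,P)$ is perfect over $R'$, and its reduction is
$\RHom(\cO_{x_0},\cO_{x_0})$. So it is represented by a complex of free
modules which starts with a module of rank one in degree zero. The identity of
$P$ reduces to a nonzero class. It follows that
$$\Ext^{<0}(P_\eta,P_\eta)=0,\qquad\End(P_\eta)=k(x).$$
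Apply Lemma \ref{finite} to the cohomology sheaves of $P$ modulo torsion,
viewed as sheaves on $\cX$. We find that $P_\eta$ has finite support. Its
endomorphisms form a field, so the support is a single point. If $P_\eta$ had
two nonzero cohomology sheaves, a nonzero map from the highest to the lowest
would give a nonzero $\Ext$ class of negative degree
\cite[Lemma 4.5]{Hu1}. So $P_\eta$ is a shift of a sheaf of finite length.
Since $\End(P_\eta)=k(x)$, this sheaf has dimension one over $k(x)$.

\medskip
\noindent{\it Step 2. Only one $\cF^i$ is nonzero.}
By Step 1 the support of $\cK_\eta$ maps bijectively to $\cX_\eta$ under
$p_1$. This map is proper, hence finite. At each point of the support the
derived fibre of $\cK_\eta$ is concentrated in one degree. By the local
criterion of flatness, $\cK_\eta$ is near this point a shift of a sheaf flat
over $\cX_\eta$ (cf.\ \cite[Lemma 3.31]{Hu1}). So the supports of the sheaves
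$\cF^i_\eta$ are disjoint. Their images are disjoint closed analytic subsets
which cover the connected space $\cX_\eta$. Hence exactly one of the $\cF^i$
is nonzero. Call it $\cF$.

Let $\cZ\subset\cW$ be the formal subscheme defined by the annihilator of
$\cF$. It is flat over $R$. The fibres of $\cF_\eta$ have length one, so by
Nakayama's lemma $\cF_\eta$ is an invertible twisted sheaf on $\cZ_\eta$.
Therefore $p_1:\cZ_\eta\to\cX_\eta$ is finite and flat of degree one, that is,
an isomorphism.

\medskip
\noindent{\it Step 3. The closed fibre of $\cZ$ is supported on a graph.}
Since $\cZ$ is flat over $R$ and $\cZ_\eta$ has pure dimension $2n$, the
closed fibre of $\cZ$ has pure dimension $2n$. It is the support of
$\cF/t\cF$. Let $Z=\sum m_jZ_j$ be the cycle of this sheaf. By \eqref{class}
the cohomology class of $Z$ is $\pm[\Delta]$. As $Z$ is effective, the sign is
$+$, and $\cF$ sits in even degree.

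Put $d=\int_X\omega^{2n}$ and
$d_i(Z_j)=\int_{Z_j}p_1^*\omega^i\,p_2^*\omega^{2n-i}\geq0$. Then
$$\sum_jm_j\,d_i(Z_j)=d\qquad(0\leq i\leq2n).$$
The integral of $p_1^*\sigma^n\,p_2^*\bar\sigma^n$ over $Z$ is nonzero. So
some component, say $Z_0$, dominates both factors, and $d_0(Z_0)$ and
$d_{2n}(Z_0)$ are at least $d$. By the Khovanskii--Teissier inequalities
\cite[\S1.6]{La}, $d_i(Z_0)\geq d$ for all $i$. Since
$p_1^*\omega+p_2^*\omega$ is ample, it follows that $Z=Z_0$ and that both
projections of $Z_0$ have degree one.

Thus $Z$ is the closure of the graph of a birational automorphism $g$. The
canonical bundle is trivial, so $g$ is an isomorphism in codimension one. It
preserves the ample class $\omega$, so it is biregular. It acts trivially on
cohomology because $[Z]=[\Delta]$.

\medskip
\noindent{\it Step 4. Conclusion.}
By Step 3 the morphism $p_1:\cZ\to\cX$ is finite. The algebra
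$p_{1*}\cO_\cZ$ has no $t$-torsion, and agrees with $\cO_\cX$ after inverting
$t$. Since $\cX$ is normal, $p_1$ is an isomorphism. So $\cF$ is a torsion-free
twisted sheaf of rank one on the regular formal scheme $\cZ\simeq\cX$, and is
invertible after inverting $t$. Its double dual $\cL$ is invertible, and
$\cL/\cF$ is killed by a power of $t$. Hence \eqref{class} becomes
$[K]=[\cL/t\cL]$.

The sheaf $\cL/t\cL$ is a twisted line bundle on the graph $\Gamma_g$.
Therefore
$$v(K)=[\Gamma_g]\circ\exp(e_b)\quad\text{for some }b\in N.$$
Taking cohomology classes gives $b=0$. This proves Theorem \ref{torelli}.\qed

\section{Relations between the Lefschetz operators}

From now on $X$ satisfies the hypotheses of Theorem \ref{general}. The goal of
this section is the following ungraded form of that theorem.

\begin{prop}\label{ungraded}
There is a homomorphism of Lie algebras $\rho':\g_{NS}(X)\to\cA$ such that
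$\cl\circ\rho'$ is the natural inclusion and $\rho'(\sE_a)=e_a$ for all
$a\in N$.
\end{prop}

\subsection{The operators $f_b$ and the group $\Gamma$}
Choose a Fourier partner as in Definition \ref{partner}, and put
$\varphi=\kappa(\cE)\sqrt{\td_{X\times Y}}$. Write $c_1(\cE)/\rk\cE=B+B'$ with
$B\in N$ and $B'\in\NS(Y)_\Q$. Then
$$v(\cE)=\exp(e_{B'})\circ\varphi\circ\exp(e_B),$$
so $\varphi$ is an invertible correspondence. Conjugation by $\cl(\varphi)$
identifies the part of degree $-2$ of $\g_{tot}(X)$ with the part of degree
$2$ of $\g_{tot}(Y)$. It preserves Hodge classes, because $\varphi$ is
algebraic. So there is a linear isomorphism $\psi:N\to\NS(Y)_\Q$ such that the
elements
$$f_b=\varphi^{-1}\circ e_{\psi(b)}\circ\varphi\in\cA\qquad(b\in N)$$
satisfy $\cl(f_b)=\sF_b$. They depend linearly on $b$ and commute with each
other. Moreover $e_a^{2n+1}=f_b^{2n+1}=0$.

Let $\Gamma\subset\cA^\times$ be the group of all elements
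$\exp(e_B)\,v(K)\exp(-e_B)$, where $K$ is the kernel of a Fourier--Mukai
autoequivalence of $D^b(X,\alpha)$. Tensoring with line bundles on $X$ and on
$Y$ shows that
\begin{equation}\label{lattices}
\exp(e_a)\in\Gamma\ \text{ for }a\in\NS(X),\qquad
\exp(f_b)\in\Gamma\ \text{ for }b\in\psi^{-1}\NS(Y).
\end{equation}

\begin{lemma}\label{unipotent}
If $u,u'\in\Gamma$ are unipotent and $\cl(u)=\cl(u')$, then $u=u'$.
\end{lemma}

\begin{proof}
The automorphisms of $X$ which act trivially on cohomology form a finite
group, since they fix a polarization and $H^0(X,T_X)=0$. By Theorem
\ref{torelli} the kernel of $\cl$ on $\Gamma$ is finite. It contains
$u^ku'^{-k}$ for all $k$. Two of these elements coincide, so $u^m=u'^m$ for
some $m>0$. Now take logarithms.
\end{proof}

\subsection{Anisotropic planes}
Define trilinear maps $T,T':N^3\to\cA$ by
$$T(a,b,c)=[[e_a,f_b],e_c]-e_{\{a,b,c\}},\qquad
T'(a,b,c)=[[e_b,f_a],f_c]+f_{\{a,b,c\}}.$$
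By the Jacobi identity both are symmetric in $a$ and $c$. Their cohomology
classes vanish by \eqref{jordan}. We will show that $T=T'=0$.

Call a two-dimensional subspace $\Pi\subset N$ {\it admissible} if it has
signature $(1,1)$ and contains no nonzero isotropic vector.

\begin{prop}\label{plane}
The maps $T$ and $T'$ vanish on $\Pi^3$ for every admissible plane $\Pi$.
\end{prop}

\begin{proof}
Identify $\Pi$ with a real quadratic field $k$ so that
$(x,x)=\lambda x\bar x$ for some $\lambda\in\Q^\times$. Here the bar is the
Galois conjugation. Then $\{a,b,c\}=2\lambda a\bar bc$. For $y\in k$ put
$f'_y=f_{\bar y/\lambda}$ and $\sF'_y=\cl(f'_y)$. The relations \eqref{jordan}
become
$$[[\sE_x,\sF'_y],\sE_z]=\sE_{2xyz},\qquad
[[\sE_x,\sF'_y],\sF'_z]=-\sF'_{2xyz}.$$
The algebra $\mathfrak{so}(\Pi)\oplus\Q\sH$ acts faithfully on $\Pi$, so
$[\sE_x,\sF'_y]$ depends only on $xy$. We have thus identified
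$\mathfrak{so}(\Pi\oplus U)$ with $\mathfrak{sl}_2(k)$. Its action integrates
to a representation of $SL_2(k)$ on $H^\bullet(X,\Q)$, in which
$$\begin{pmatrix}1&x\\0&1\end{pmatrix}\mapsto\exp(\sE_x),\qquad
\begin{pmatrix}1&0\\y&1\end{pmatrix}\mapsto\exp(\sF'_y).$$

For $x,y\in k$ put $\epsilon=1+xy$ and
$$D(x,y)=\exp(-f'_{y\bar\epsilon})\exp(e_x)\exp(f'_y)\exp(-e_{x\bar\epsilon}).$$
This is a polynomial map from the $\Q$-vector space $k^2$ to a
finite-dimensional subspace of $\cA$. If $\epsilon\bar\epsilon=1$, the matrix
identity
$$\begin{pmatrix}1&0\\-y/\epsilon&1\end{pmatrix}
\begin{pmatrix}1&x\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\y&1\end{pmatrix}
\begin{pmatrix}1&-x/\epsilon\\0&1\end{pmatrix}
=\begin{pmatrix}\epsilon&0\\0&\epsilon^{-1}\end{pmatrix}$$
shows that $\cl D(x,y)$ is the image of
$\operatorname{diag}(\epsilon,\epsilon^{-1})$.

\begin{lemma}\label{dense}
For all $x\in k^\times$ and $y,z\in k$ such that $\epsilon=1+xy$ has norm one,
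\begin{equation}\label{conjugation}
D(x,y)\,e_z=e_{\epsilon^2z}\,D(x,y),\qquad
D(x,y)\,f'_z=f'_{\bar\epsilon^2z}\,D(x,y).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lattices} there is a nonzero ideal $\mathfrak a$ in the ring of
integers of $k$ such that $\exp(e_x)$ and $\exp(f'_x)$ lie in $\Gamma$ for all
$x\in\mathfrak a$. By linearity we may assume $z\in\mathfrak a$.

Suppose first that $x,y\in\mathfrak a$. Then $\epsilon$ is a unit and
$D=D(x,y)$ lies in $\Gamma$. The elements $D\exp(e_z)D^{-1}$ and
$\exp(e_{\epsilon^2z})$ of $\Gamma$ are unipotent and have the same cohomology
class. By Lemma \ref{unipotent} they are equal. Taking logarithms gives the
first identity, and the second is obtained in the same way.

Now regard \eqref{conjugation} as a system of equations in $(x,\epsilon)$,
with $y=(\epsilon-1)/x$. Fix a nonzero $x\in\mathfrak a$. By Dirichlet's
theorem there are infinitely many units $\epsilon$ of norm one with
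$\epsilon\equiv1$ modulo $x\mathfrak a$. For these $y\in\mathfrak a$, so the
equations hold. Such units are Zariski dense in the conic
$\epsilon\bar\epsilon=1$. Hence the equations hold for every $\epsilon\in k$
of norm one. Finally, for fixed $\epsilon$ they are rational in $x$ and hold
on the Zariski dense subset $\mathfrak a\setminus\{0\}$ of $k$. So they hold
for all $x\neq0$.
\end{proof}

Let $x_0,y_0\in k^\times$ be such that $w=x_0y_0/2$ satisfies $\bar w=-w$.
This says that the vectors $x_0$ and $\bar y_0/\lambda$ of $\Pi$ are
orthogonal. For $s\in\Q^\times$ put
$$x=sx_0,\qquad y=\frac{sy_0}{1-s^2w},\qquad
\epsilon=1+xy=\frac{1+s^2w}{1-s^2w}.$$
Then $\epsilon$ has norm one, so Lemma \ref{dense} applies. Expanding at $s=0$
we get
$$D(x,y)=1+s^2[e_{x_0},f'_{y_0}]+O(s^3),\qquad
\epsilon^{\pm2}=1\pm2s^2x_0y_0+O(s^4).$$
The coefficients of $s^2$ in \eqref{conjugation} give
$$[[e_{x_0},f'_{y_0}],e_z]=e_{2x_0y_0z},\qquad
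[[e_{x_0},f'_{y_0}],f'_z]=-f'_{2x_0y_0z}.$$
In other words $T(a,b,c)=T'(a,b,c)=0$ whenever $a,b,c\in\Pi$ and $(a,b)=0$.
By symmetry the same holds when $(b,c)=0$.

Let $b_1,b_2$ be an orthogonal basis of $\Pi$, and put $q_i=(b_i,b_i)$. Among
the values of $T$ on basis vectors, only $T(b_1,b_1,b_1)$ and $T(b_2,b_2,b_2)$
can be nonzero. The vectors $b_1+b_2$ and $q_2b_1-q_1b_2$ are orthogonal, so
$$0=T(b_1+b_2,\;q_2b_1-q_1b_2,\;b_1)=q_2\,T(b_1,b_1,b_1).$$
Likewise $T(b_2,b_2,b_2)=0$. The same argument applies to $T'$. This proves
Proposition \ref{plane}.
\end{proof}

\begin{cor}\label{identities}
The maps $T$ and $T'$ vanish on $N^3$.
\end{cor}

\begin{proof}
If $\dim N=2$, then $N$ is admissible by $(*)$. Assume $\dim N\geq3$. Two
vectors $a,b$ span an admissible plane exactly when
$$\delta(a,b)=(a,b)^2-(a,a)(b,b)$$
is positive and is not a square in $\Q$.

Such a pair exists. Indeed, take $a$ ample, and take nonzero orthogonal
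vectors $b_1,b_2$ in the negative definite space $a^\perp$. The numbers
$\delta(a,b_i)$ are positive. If both are squares, we may rescale the $b_i$ so
that both equal $1$, and then $\delta(a,b_1+b_2)=2$.

For such a pair choose a prime $p$ at which $\delta(a,b)$ is not a square. The
conditions $\delta>0$ and $\delta\notin\Q_p^2$ are open in the real and
$p$-adic topologies. By weak approximation, the pairs which span admissible
planes are Zariski dense in $N^2$. By Proposition \ref{plane} the polynomial
maps $T(a,b,a)$ and $T'(a,b,a)$ vanish on these pairs, hence identically.
Since $T$ and $T'$ are symmetric in the outer arguments, polarization gives
$T=T'=0$.
\end{proof}

\subsection{Proof of Proposition \ref{ungraded}}
Let $\mathfrak l_0\subset\cA$ be the span of the elements $[e_a,f_b]$. By
Corollary \ref{identities}, bracketing with $\mathfrak l_0$ preserves the
spaces $e_N=\{e_a\}$ and $f_N=\{f_b\}$. By the Jacobi identity it preserves
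$\mathfrak l_0$ as well. So
$$\mathfrak l=f_N+\mathfrak l_0+e_N$$
is a finite-dimensional Lie subalgebra of $\cA$, and $\cl$ maps it onto
$\g_{NS}(X)$.

The map $\cl$ is injective on $e_N$ and on $f_N$. Comparing degrees in
cohomology, we see that its kernel on $\mathfrak l$ lies in $\mathfrak l_0$.
If $y$ is in this kernel, then $[y,e_c]\in e_N$ and $[y,f_c]\in f_N$ have zero
class, so they vanish. Thus $\mathfrak l$ is a central extension of the
semisimple Lie algebra $\g_{NS}(X)$, and such an extension splits.

On the other hand $\mathfrak l=[\mathfrak l,\mathfrak l]$, because
$\{a,a,c\}=2(a,a)c$ and $T=T'=0$. Hence the kernel is zero. We let $\rho'$ be
the inverse of $\cl:\mathfrak l\to\g_{NS}(X)$.\qed

\section{Conjecture \ref{conj} for varieties with a Fourier partner}

\subsection{Proof of Theorem \ref{general}}
We conjugate $\rho'$ to a homogeneous lift, by a variant of the classical
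argument for the conjugacy of $\mathfrak{sl}_2$-triples with a given nilpotent
element.

Fix a nonisotropic $a\in N$ and put $h'=\rho'(\sH)$. In the triple
$(e_a,h',\rho'(\Lambda_a))$ the outer elements are nilpotent. Hence $\cA$,
under left multiplication or under the adjoint action, is a direct sum of
finite-dimensional $\mathfrak{sl}_2$-modules of bounded dimension. By the
{\it weight} of an element we mean its eigenvalue for $\ad h'$.

Let $h'_0$ be the component of $h'$ in $\cA_0$, and put
$$h=\tfrac12\big(h'_0-(h'_0)^t\big)\in\cA_0 .$$
We claim that
\begin{equation}\label{three}
[h,e_b]=2e_b\ \ (b\in N),\qquad h\in[e_a,\cA],\qquad\cl(h)=\sH .
\end{equation}
These properties hold for $h'$. They hold for $h'_0$, since $e_b$ is
homogeneous and $\cl$ is graded. They hold for $-(h'_0)^t$, since
transposition reverses products, fixes $e_b$, and takes $\sH$ to $-\sH$. This
proves \eqref{three}.

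Let $\cC$ be the set of elements of $\cA$ which commute with all $e_b$ and
have zero cohomology class. It is closed under multiplication and stable under
$\ad h'$. By \eqref{three}, the element $x=h-h'$ lies in $\cC$ and in the
image of $\ad e_a$. In a finite-dimensional $\mathfrak{sl}_2$-module, a vector
in both the kernel and the image of the raising operator is a sum of vectors
of positive weight. So $x=\sum_{j\geq1}x_j$, with $x_j\in\cC$ of weight $j$.
Define
$$u_0=1,\qquad u_m=-\frac1m\sum_{j=1}^mx_ju_{m-j}\quad(m\geq1).$$
For $m\geq1$ the element $u_m$ lies in $\cC$ and has weight $m$. The weights
in $\cA$ are bounded, so $u=\sum u_m$ is a finite sum and $u-1$ is nilpotent.
The recursion says that $[h',u]=-xu$, that is, $uh'u^{-1}=h$.

Put $\rho=u\rho'u^{-1}$. Since $u-1\in\cC$, we have $\cl\circ\rho=\cl\circ\rho'$
and $\rho(\sE_b)=e_b$. Moreover $\rho(\sH)=h$ lies in $\cA_0$, and $h^t=-h$.

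Let $b\in N$ be nonisotropic and $y=\rho(\Lambda_b)$. The relations
$[e_b,y]=h$ and $[h,y]=-2y$ are also satisfied by the component $y'$ of $y$ in
$\cA_{-1}$. So $y-y'$ is killed by $\ad e_b$ and has eigenvalue $-2$ for
$\ad h$. In a sum of finite-dimensional $\mathfrak{sl}_2$-modules this forces
$y=y'$. The operators $\Lambda_b$ span $\g_{-2}$, so
$\rho(\g_{-2})\subset\cA_{-1}$. Finally $\g_0=[\g_2,\g_{-2}]$, so
$\rho(\g_0)\subset\cA_0$. This proves Theorem \ref{general}, and with it
Theorem \ref{main}.\qed

\subsection{Proof of Corollary \ref{ck}}
Let $(a,a)\neq0$, and let the triple $(e_a,h,\rho(\Lambda_a))$ act on $\cA$ by
left multiplication. Since $e_a^{2n+1}=0$, all irreducible summands have
highest weight at most $2n$. Hence $\prod_{j=-2n}^{2n}(h-j)=0$. Let $\pi_i$ be
the Lagrange polynomial in $h$ which projects onto the eigenvalue $i-2n$.
Part (1) follows from $h\in\cA_0$, $\cl(h)=\sH$ and $h^t=-h$.

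In an irreducible $\mathfrak{sl}_2$-module, the $k$-th power of the raising
operator maps the weight space $-k$ isomorphically onto the weight space $k$.
The inverse is a scalar multiple of the $k$-th power of the lowering operator.
The Casimir element separates the finitely many irreducible modules that occur
in $\cA$. So the inverse of $e_a^k:\pi_{2n-k}\cA\to\pi_{2n+k}\cA$ is left
multiplication by $\rho(\Lambda_a)^k$ times a polynomial in the Casimir
element. This product lies in $\cA_{-k}$, which proves (2).\qed

\end{document}
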